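\documentclass[journal,onecolumn,10pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{The Asymptotic Rate of Orthogonality-Free Spherical Sets and Bounds on the Chromatic Number of Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Witsenhausen asked in 1974 for the largest measure of a subset of the unit sphere in $\R^n$ with no two orthogonal points. Kalai's \emph{double cap conjecture} predicts the value $2^{-n/2+o(n)}$. We prove this asymptotic prediction. More generally, when the inner product $t$ is forbidden, we show that a spherical cap has the optimal exponential rate if and only if $t\le 1/3$. We also show that the chromatic number of $\R^n$ lies between $(1+\sqrt2-o(1))^n$ and $(3\sqrt3/2+o(1))^n$. This narrows the classical range $[1.239,3]$ for the base to $[2.414,2.599]$. The main step prescribes the energy in three subblocks of the coordinates, and thereby widens one forbidden inner product to an almost forbidden interval whose length does not depend on $n$.
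\end{abstract}

\section{Introduction}
A spherical code excludes a whole range of angles. Sets that exclude a single angle arise in the colouring of Euclidean space and in Borsuk's problem, and their size is much less well understood. The basic case is the right angle~\cite{Wit}, for which two opposite caps of radius $\pi/4$ are conjectured to be optimal~\cite{Kal}.

One step of our proof resembles subblock-constrained coding. Tandon, Kiah and Motani~\cite{TKM} bounded the rates of binary codes with prescribed weight, or energy, in each subblock. In their setting, counts in the constrained space factor over the subblocks, and Elias--Bassalygo averaging moves an arbitrary code into that space without loss of density. On the sphere, splitting the coordinates and averaging over rotations express the probability of finding a pair at a given angle as an average of products of two very smooth functions. In this paper we use that expression to find the exponential rate in Witsenhausen's problem.

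\subsection{Notation}
The uniform probability measure on a unit sphere is denoted $\sigma$, and $\omega_n$ is the volume of the unit ball in $\R^n$. All sets are Borel, and $O$ is a Haar-random orthogonal matrix. For $A\subseteq S^{n-1}$ and $-1<t<1$, fix unit vectors $x,y$ with $\ip xy=t$ and put
\[
h_A(t)\triangleq\Pr(Ox\in A,\ Oy\in A).
\]
We call $A$ an $(n,t)$-\emph{code} if $h_A(t)=0$, and write $M(n,t)$ for the supremum of $\sigma(A)$ over such codes. A set containing no pair with inner product $t$ is an $(n,t)$-code. Our constructions contain no such pair, so the results hold under either definition. The asymptotic rates are
\[
\overline\alpha(t)\triangleq\limsup_{n\to\infty}M(n,t)^{1/n},\qquad
\underline\alpha(t)\triangleq\liminf_{n\to\infty}M(n,t)^{1/n}.
\]
The forbidden distance is $d\triangleq\sqrt{2-2t}$. A cap of angular radius $\phi<\pi/2$ has measure $(\sin\phi+o(1))^n$. All distances in the cap $C_t(c)\triangleq\{x:\ip xc>\sqrt{(1+t)/2}\}$ are below $d$, and hence
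\begin{equation}\label{eq:cap}
\underline\alpha(t)\ge\sqrt{(1-t)/2}.
\end{equation}
Finally, $\chi(\R^n)$ and $\chi(\Q^n)$ are the least numbers of colours with which these spaces can be coloured so that points at distance $1$ get different colours. Colour classes need not be measurable.

\subsection{Previous Work}
Witsenhausen~\cite{Wit} gave the bound $1/n$ for orthogonality-free sets. Frankl and Wilson~\cite{FW} proved exponential decay, and Raigorodskii's refinement~\cite{R99} gives $(\sqrt3/2+o(1))^n$; see~\cite{Kal}. For colourings, the best earlier bounds known to us are $(1.239+o(1))^n\le\chi(\R^n)\le(3+o(1))^n$, due to Raigorodskii~\cite{R00} and to Larman and Rogers~\cite{LR}. Bachoc, Passuello and Thiery~\cite{BPT} raised the lower base to $1.268$ for measurable colourings.

Several of our steps have precedents. Frankl and R\"odl~\cite{FR} widened a forbidden value to an interval by a density increment, at an exponential cost in size. The smoothness of spherical means in high dimension goes back to Stein~\cite{Stein}. Following an inner product along correlated Gaussian inputs is familiar from work on disorder chaos and overlap gaps~\cite{Cha,Gam}. Our constructions modify the separated Voronoi cells of~\cite{LR}. The passage from arbitrary colourings to measurable sets follows the spectral method of Furstenberg~\cite{Fur}. We recall a passage of this kind for the plane in a 2026 preprint of OpenAI, and use no result from it. We do use the following facts about integer points on spheres.

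\begin{theorem}[Pommerenke~\cite{Pom}; Magyar~\cite{Mag}, see also~\cite{LM}]\label{thm:lattice}
Fix $n\ge5$. For a positive integer $N$, let $\sigma_N$ be the uniform probability measure on $S^{n-1}\cap N^{-1}\Z^n$.
\begin{enumerate}
\item[(i)] The measures $\sigma_N$ converge weakly to $\sigma$ as $N\to\infty$.
\item[(ii)] For each $\eta>0$ there are positive integers $q,L$ such that, for all large $N$, the inequality $|\int e^{2\pi i\ip\xi v}d\sigma_N(v)|\le\eta$ holds for every $\xi\in\R^n$ at distance more than $L$ from $(N/q)\Z^n$.
\end{enumerate}
\end{theorem}

\subsection{Our Contributions}
\begin{enumerate}
\item Using subblock energy constraints, we show that an $(n,t)$-code has very few pairs with inner product near $t$ (Section~\ref{sec:size}).
\item We prove that \eqref{eq:cap} is tight for $t\le1/3$. In particular $M(n,0)=2^{-n/2+o(n)}$ (Section~\ref{sec:rate}). For $t>1/3$, the inequality is strict (Proposition~\ref{prop:GV}).
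\item We bound the rate for $t$ near $1$, and obtain the stated bounds on $\chi(\R^n)$ (Section~\ref{sec:colour}).
\end{enumerate}

\section{Bounds on Optimal Size}\label{sec:size}

\subsection{Averaging and deletion bounds}
Fixing a single coordinate gives a bound of Elias--Bassalygo type.

\begin{proposition}\label{prop:EB}
If $n\ge3$ and $-1<t'\le t<1$, then $M(n,t)\le M(n-1,t')$.
\end{proposition}
\begin{IEEEproof}
Choose $s\in[0,1)$ with $s^2+(1-s^2)t'=t$. For an $(n,t)$-code $A$, let $A_O=\{x\in S^{n-2}:O(s,\sqrt{1-s^2}\,x)\in A\}$. Then $\E\,\sigma(A_O)=\sigma(A)$ and $\E\,h_{A_O}(t')=h_A(t)=0$.
\end{IEEEproof}

A random construction in the spirit of Gilbert and Varshamov beats the cap when $t>1/3$.

\begin{proposition}\label{prop:GV}
If $1/3<t<1$, then $\underline\alpha(t)>\sqrt{(1-t)/2}$.
\end{proposition}
\begin{IEEEproof}
Since $t>1/3$, there is $\epsilon>0$ with $\sqrt{(1+t)/2}-\epsilon>(d/2)\sqrt{2+2\epsilon}$. Take $N=\lfloor e^{n\epsilon^2/2}/8\rfloor$ independent uniform centres $c_i$, and set
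\[
A_i=\{x\in C_t(c_i):\ \ip x{c_i-c_j}>(d/2)|c_i-c_j|\text{ for all }j\ne i\}.
\]
Distances within one $A_i$ are below $d$. Distances between $A_i$ and $A_j$ exceed $d$, as projection onto $c_i-c_j$ shows. For $x\in C_t(c_i)$, the condition indexed by $j$ holds whenever $|\ip{c_j}x|\le\epsilon$ and $|\ip{c_j}{c_i}|\le\epsilon$. It therefore fails with probability at most $4e^{-n\epsilon^2/2}$. Thus $\E\,\sigma(\bigcup_iA_i)\ge(N/2)\,\sigma(C_t)$.
\end{IEEEproof}

\subsection{Pairs with nearly the forbidden inner product}
For an integer $\lambda\ge1$, let $P_k^\lambda$ be the Gegenbauer polynomial of degree $k$, normalized by $P_k^\lambda(1)=1$. By the Funk--Hecke formula, the operator
\[
T_sF(p)\triangleq\text{the mean of $F$ over }\{x\in S^{2\lambda+1}:\ip xp=s\}
\]
multiplies spherical harmonics of degree $k$ by $P_k^\lambda(s)$. We first need a derivative bound that is uniform in $k$.

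\begin{lemma}\label{lem:geg}
For all $k\ge0$ and $|s|<1$, we have
$\left|\frac{d^\lambda}{ds^\lambda}P_k^\lambda(s)\right|\le\left(64\lambda/(1-s^2)^2\right)^\lambda$.
\end{lemma}
\begin{IEEEproof}
Write $s=\cos\theta$ with $0<\theta<\pi$. Laplace's integral~\cite{Sze} reads
\[
P_k^\lambda(s)=c_\lambda\int_{-1}^1(\cos\theta+iu\sin\theta)^k(1-u^2)^{\lambda-1}du,
\]
where $c_\lambda^{-1}=\int_{-1}^1(1-u^2)^{\lambda-1}du\ge2/\lambda$. In particular $|P_k^\lambda(s)|\le1$. Put $\zeta=\cos\theta+iu\sin\theta$, so that $1-u^2=(\zeta-e^{i\theta})(\zeta-e^{-i\theta})/\sin^2\theta$. The integrand is a polynomial in $\zeta$, and we may integrate along the two radii ending at $e^{\pm i\theta}$. For $k\ge1$ this gives
\begin{equation}\label{eq:decay}
|P_k^\lambda(s)|\le\frac{\lambda}{\sin\theta}\left(\frac2{\sin^2\theta}\right)^{\lambda-1}\int_0^1r^k(1-r)^{\lambda-1}dr\le\left(\frac{2\lambda}{k(1-s^2)}\right)^\lambda .
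\end{equation}
The lemma is trivial for $k<\lambda$. Otherwise, iterating $(P_k^\lambda)'=\frac{k(k+2\lambda)}{2\lambda+1}P_{k-1}^{\lambda+1}$ bounds the $\lambda$th derivative by
\[
\left(\frac{k(k+2\lambda)}{2\lambda}\right)^\lambda|P_{k-\lambda}^{2\lambda}(s)|.
\]
For $k<2\lambda$ this is at most $(4\lambda)^\lambda$. For $k\ge2\lambda$, it is at most $(k^2/\lambda)^\lambda\big(8\lambda/(k(1-s^2))\big)^{2\lambda}$ by \eqref{eq:decay}.
\end{IEEEproof}

The next proposition is the subblock step. Its bound can be made smaller than any given exponential by choosing $\delta$ small, independently of $n$.

\begin{proposition}\label{prop:band}
Let $n=4\lambda+3$ and $t\ne0$. Let $\delta>0$ satisfy $b\triangleq1-|t|e^{2\delta}>0$, and put $W=\{te^w:|w|\le\delta\}$. Every $(n,t)$-code $A$ satisfies
\begin{equation}\label{eq:band}
(\sigma\otimes\sigma)\{(x,y)\in A^2:\ip xy\in W\}\le8n\delta\,(256e\delta/b^2)^\lambda .
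\end{equation}
\end{proposition}
\begin{IEEEproof}
Split the coordinates into subblocks of lengths $1$, $2\lambda+1$ and $2\lambda+1$. We use words with subblock energies $(s^2,1-s^2,0)$ and $(s^2,0,1-s^2)$. With $w$ uniform on $S^{2\lambda}$, the densities of the rotated code among these words are
\[
f_O(s)=\Pr\nolimits_w\big(O(s,\sqrt{1-s^2}\,w,0)\in A\big),\qquad
g_O(s)=\Pr\nolimits_w\big(O(s,0,\sqrt{1-s^2}\,w)\in A\big).
\]
The inner product of a word of the first kind with one of the second depends only on the first subblock. Therefore
\begin{equation}\label{eq:factor}
h_A(ss')=\E_O[f_O(s)\,g_O(s')].
\end{equation}

We claim that, for distinct $s_0,\dots,s_\lambda$ with $1-s_j^2\ge b$, the divided difference of $f_O$ satisfies
\begin{equation}\label{eq:dd}
\E_O\big|f_O[s_0,\dots,s_\lambda]\big|\le B^\lambda,\qquad B\triangleq64e/b^2.
\end{equation}
Let $F$ be the indicator of $O^{-1}A$ on the unit sphere $S^{2\lambda+1}$ of the first two subblocks. If $Q$ is an orthogonal map of those subblocks, then $f_{OQ}(s)=T_sF(Qe_1)$. On harmonics of degree $k$, the divided difference of the operators $T_s$ has eigenvalue $P_k^\lambda[s_0,\dots,s_\lambda]$. By Lemma~\ref{lem:geg} and the mean value theorem, its modulus is at most $(64\lambda/b^2)^\lambda/\lambda!\le B^\lambda$. Since $\|F\|_2\le1$, averaging over $Q$ and then over $O$ proves \eqref{eq:dd}. The same bound holds for $g_O$.

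Let $u,v$ be independent and uniform on $[-\delta,\delta]$, and put $s=\sqrt{|t|}\,e^u$ and $s'=(t/\sqrt{|t|})\,e^v$. For fixed $O$, define
\[
\bar f=\E_uf_O(s),\quad \bar g=\E_vg_O(s'),\quad p=\Pr\nolimits_u(f_O(s)=0),\quad p'=\Pr\nolimits_v(g_O(s')=0).
\]
When $v=-u$ we have $ss'=t$. Hence \eqref{eq:factor} and Fubini's theorem give $p+p'\ge1$ for almost every $O$.

Take independent copies $s_0,\dots,s_\lambda$ of $s$. They differ by at most $2\delta$. If $f_O$ vanishes at $s_1,\dots,s_\lambda$, then
\[
f_O(s_0)=f_O[s_0,\dots,s_\lambda]\prod_{j=1}^\lambda(s_0-s_j).
\]
Taking expectations and using \eqref{eq:dd} gives $\E_O[p^\lambda\bar f]\le(2\delta B)^\lambda$. Likewise $\E_O[(p')^\lambda\bar g]\le(2\delta B)^\lambda$. Since $\max\{p,p'\}\ge1/2$ and $\bar f,\bar g\le1$, we obtain
\[
\E_{u,v}\,h_A(te^{u+v})=\E_O[\bar f\bar g]\le2(4\delta B)^\lambda .
\]
The density of $u+v$ is at least $1/(4\delta)$ on $[-\delta,\delta]$, so $\int_Wh_A\le8\delta(4\delta B)^\lambda$. Finally, the density of $\ip xy$ under $\sigma\otimes\sigma$ is at most $n$, which yields \eqref{eq:band}.
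\end{IEEEproof}

\section{Asymptotic Bounds on Rate}\label{sec:rate}
We will round random points of space to codewords and follow the inner product of two rounded points as their correlation varies. Two lemmas prepare for this.

If $0<a<\overline\alpha(t)$, then Proposition~\ref{prop:EB} with $t'=t$ supplies $(n,t)$-codes $A$ with $\sigma(A)\ge a^n$ for infinitely many $n\equiv3\pmod4$. Limits in this section are taken along such a sequence.

\begin{lemma}\label{lem:round}
Let $t\ne0$, $0<a<\overline\alpha(t)$ and $\eta>0$. There are a constant $\epsilon>0$, closed sets $A^*\subseteq S^{n-1}$ with $\sigma(A^*)\ge a^n/2$, and probability measures $\mu_z$ on $S^{n-1}$, measurable in $z\in\R^n$, with the following properties.
\begin{enumerate}
\item[(i)] With $u(z)\triangleq\operatorname{dist}(z,A^*)$, the measure $\mu_z$ is supported within distance $u(z)+\eta$ of $z$.
\item[(ii)] $\sup_{z,z'}(\mu_z\otimes\mu_{z'})\{|\ip xy-t|<\epsilon\}\to0$.
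\end{enumerate}
\end{lemma}
\begin{IEEEproof}
Let $B(x,r)$ be the set of points of the sphere at distance less than $r$ from $x\in S^{n-1}$. Put $v=\sigma(B(x,\eta/2))\ge e^{-O(n)}$ and
\[
A^*=\{x\in S^{n-1}:\sigma(A\cap B(x,\eta))\ge va^n/2\}.
\]
This set is closed. A maximal $\eta$-separated subset of its complement has at most $1/v$ points, and the $\eta$-balls around them cover the complement. Thus $\sigma(A\setminus A^*)\le a^n/2$.

Choose measurably a point $\pi(z)\in A^*$ nearest to $z$, and let $\mu_z$ be uniform on $A\cap B(\pi(z),\eta)$. This gives (i). Each $\mu_z$ has density at most $e^{Cn}$ with respect to $\sigma$, where $C$ depends only on $a$ and $\eta$. Choose $\delta$ so small that the right side of \eqref{eq:band} is $o(e^{-2Cn})$. Then (ii) holds for any $\epsilon$ with $(t-\epsilon,t+\epsilon)\subseteq W$.
\end{IEEEproof}

To \emph{round} a random pair $(Z,Z')$ means to draw $(x,y)$ from $\mu_Z\otimes\mu_{Z'}$. Put $\tilde x=(1,x)/\sqrt2$ and $m_k(z)=\int\tilde x^{\otimes k}d\mu_z(x)$. Then $|m_k|\le1$, and the rounded pair satisfies
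\begin{equation}\label{eq:mom}
\E\left(\frac{1+\ip xy}2\right)^k=\E\ip{m_k(Z)}{m_k(Z')}.
\end{equation}
The second lemma says that an analytic family which starts entirely below a gap stays below it.

\begin{lemma}\label{lem:cont}
Let $\Omega$ be the open unit disc or the open right half-plane, and let $J=\Omega\cap\R$. Fix $t\in(-1,1)$ and $\epsilon>0$. Let $X_{n,p}$, for $p\in J$, be random variables in $[-1,1]$ such that
\begin{enumerate}
\item[(a)] each function $p\mapsto\E((1+X_{n,p})/2)^k$ extends holomorphically to $\Omega$ with modulus at most $1$;
\item[(b)] $\Pr(|X_{n,p}-t|<\epsilon)\to0$ for every $p\in J$.
\end{enumerate}
If $\Pr(X_{n,p}\ge t)\to0$ for all $p$ in some nonempty open interval, then this holds for all $p\in J$.
\end{lemma}
\begin{IEEEproof}
It suffices to prove the conclusion along a further subsequence of any given subsequence. By Montel's theorem and diagonalization, assume that the functions in (a) converge to holomorphic functions $H_k$ with $|H_k|\le1$. The law of $(1+X_{n,p})/2$ then converges to a measure $\nu_p$ on $[0,1]$ with moments $H_k(p)$.

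Put $\beta_\pm=(1+t\pm\epsilon)/2$, after reducing $\epsilon$ so that both lie in $(0,1)$. By (b), $\nu_p$ has no mass in $(\beta_-,\beta_+)$. Call $p$ \emph{good} if $\nu_p$ is supported in $[0,\beta_-]$, or equivalently if $H_k(p)\le\beta_-^k$ for all $k$. The good set is closed in $J$ and contains an open interval.

Let $I\subset J$ be a nondegenerate compact interval of good points. The two-constants theorem~\cite{Ran} gives $|H_k(p)|\le\beta_-^{k\,w(p)}$, where $w(p)$ is the harmonic measure of $I$ in $\Omega\setminus I$. The endpoints of a slit are regular boundary points, so $w(p)\to1$ as $p$ approaches either of them. For real $p$ close to an endpoint we thus have $\beta_-^{w(p)}<\beta_+$. Letting $k\to\infty$ in
\[
\nu_p([\beta_+,1])\,\beta_+^k\le H_k(p)\le\beta_-^{k\,w(p)}
\]
shows that $p$ is good. Hence the maximal good interval containing $I$ has no endpoint in $J$, and every $p\in J$ is good.
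\end{IEEEproof}

\subsection{The exact rate for $t\le1/3$}

\begin{theorem}[Asymptotic optimality of caps]\label{thm:main}
For $-1<t\le1/3$, we have
\[
\lim_{n\to\infty}M(n,t)^{1/n}=\sqrt{(1-t)/2}.
\]
In particular, $M(n,0)=2^{-n/2+o(n)}$.
\end{theorem}
\begin{IEEEproof}
By \eqref{eq:cap}, only the upper bound is needed. Proposition~\ref{prop:EB} gives $\overline\alpha(0)\le\overline\alpha(t')$ for all $t'<0$, so we may assume $t\ne0$. Suppose that
\[
\overline\alpha(t)>a>b>\sqrt{(1-t)/2}.
\]
Apply Lemma~\ref{lem:round} with $\eta$ so small that $\sqrt{2-2a}+2\eta\le\sqrt{2-2b}$.

For large $n$, the set $A^*$ has greater measure than a cap of angular radius $\arcsin a-\eta/2$. By the spherical isoperimetric inequality, its angular $(\arccos a+\eta)$-neighbourhood is at least as large as a cap of radius $\pi/2+\eta/2$. A uniform $Z\in S^{n-1}$ therefore has $u(Z)\le\sqrt{2-2a}+\eta$ with probability $1-o(1)$. For $x$ drawn from $\mu_Z$, it follows that
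\begin{equation}\label{eq:close}
\Pr(\ip xZ\ge b)\to1.
\end{equation}

Let $g,g''$ be independent standard Gaussian vectors in $\R^n$. For $-1<\rho<1$, put $g'=\rho g+\sqrt{1-\rho^2}\,g''$. Round $(Z,Z')=(g/|g|,g'/|g'|)$ to $(x,y)$, and set $X_{n,\rho}=\ip xy$. Any vector-valued $F$ in Gaussian $L^2$, with Hermite components $F_j$ of degree $j$, satisfies Mehler's formula
\begin{equation}\label{eq:mehler}
\E\ip{F(g)}{F(g')}=\sum_{j\ge0}\rho^j\|F_j\|_2^2.
\end{equation}
Together with \eqref{eq:mom}, this verifies (a) of Lemma~\ref{lem:cont} on the unit disc. Lemma~\ref{lem:round} gives (b).

We have $\ip Z{Z'}\to\rho$ in probability. By \eqref{eq:close}, with probability $1-o(1)$ the angle between $x$ and $y$ is at least $\arccos\rho-2\arccos b-o(1)$. The choice of $b$ gives $\pi-2\arccos b>\arccos t$. Hence $\Pr(X_{n,\rho}\ge t)\to0$ for all $\rho$ near $-1$. By Lemma~\ref{lem:cont},
\begin{equation}\label{eq:upper}
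\limsup_n\E X_{n,\rho}\le t\qquad\text{for every }\rho\in(-1,1).
\end{equation}

Now apply \eqref{eq:mehler} to $F(g)=\int x\,d\mu_{g/|g|}(x)$. For $\rho>0$ every term is nonnegative, so
\[
\E X_{n,\rho}\ge\rho\sum_{i=1}^n|\E[g_iF(g)]|^2\ge\frac\rho n\big(\E\ip{F(g)}g\big)^2\ge\rho b^2-o(1).
\]
The last step uses \eqref{eq:close}, the independence of $|g|$ and $Z$, and $\E|g|\sim\sqrt n$. Since $b^2>(1-t)/2\ge t$, this contradicts \eqref{eq:upper} for $\rho$ near $1$.
\end{IEEEproof}

\emph{Remark}: Proposition~\ref{prop:GV} shows that the range of $t$ in Theorem~\ref{thm:main} cannot be enlarged.

\subsection{The rate for small forbidden distance}
Proposition~\ref{prop:EB} and Theorem~\ref{thm:main} give $\overline\alpha(t)\le1/\sqrt3$ for $t\ge1/3$. For $t$ near $1$, we improve on this by rounding a diffusion that stays close to the code.

\begin{theorem}\label{thm:small}
For $0<t<1$, we have $\overline\alpha(t)\le(1+\sqrt{1-t})/(1+\sqrt2)$.
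\end{theorem}
\begin{IEEEproof}
Suppose that $a$ lies strictly between the claimed bound and a larger value of $\overline\alpha(t)$. For small $\eta>0$, the numbers $r=d/2+2\eta$ and $\tau=d/\sqrt2-2\eta$ lie in $(0,1)$ and satisfy
\begin{equation}\label{eq:par}
a/r>(1+\tau)/(r+\tau).
\end{equation}
Apply Lemma~\ref{lem:round} with these $a$ and $\eta$.

\emph{Step 1: a stationary process near the code.} Define $\Phi$ on $[0,\infty)$ by $\Phi(0)=\ln r$ and $\Phi'(s)=1/(r+\min\{s,\tau\})$. Let $U$ be the convolution of $\Phi\circ u$ with a smooth probability density supported in the ball of radius $1/n$. Then $\nabla U$ is Lipschitz, and
\begin{equation}\label{eq:drift}
|U-\Phi\circ u|=O(1/n),\qquad|\nabla U|\le1/r,\qquad|\nabla U|\le\Phi'\circ u+O(1/n).
\end{equation}
The set $\{sx:x\in A^*,\,1\le s\le1+1/n\}$ has volume at least $\omega_na^n/2$, and $u\le1/n$ on it. Thus $\int e^{-nU}\ge c\,\omega_n(a/r)^n$ for a constant $c>0$. The set $\{u\le s\}$ has volume at most $\omega_n(1+s)^n$, and $(1+s)e^{-\Phi(s)}$ is decreasing and integrable on $[\tau,\infty)$. Hence
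\[
\int_{u>\tau}e^{-nU}\le O(n)\,\omega_n\int_\tau^\infty\big((1+s)e^{-\Phi(s)}\big)^nds\le O(n)\,\omega_n\left(\frac{1+\tau}{r+\tau}\right)^n.
\]
Let $Z_0$ have density proportional to $e^{-nU}$. By \eqref{eq:par}, $u_0\triangleq u(Z_0)\le\tau$ with probability $1-o(1)$. With an independent Brownian motion $B$ in $\R^n$, solve
\[
dZ_s=\sqrt{2/n}\,dB_s-\nabla U(Z_s)\,ds.
\]
This Langevin process is stationary and reversible. Its semigroup $P_s$ is self-adjoint, with Dirichlet form $n^{-1}\E|\nabla f(Z_0)|^2$~\cite{BGL}. As $u$ is $1$-Lipschitz,
\begin{equation}\label{eq:slow}
\E(u(Z_s)-u_0)^2=2\ip u{(1-P_s)u}\le2s/n.
\end{equation}

Let $Z'$ solve the same equation from the same $Z_0$, driven by $B'=\rho B+\sqrt{1-\rho^2}\,B''$, where $B''$ is another independent Brownian motion. Round $(Z_T,Z'_T)$ to $(x,y)$. We say that $(T,\rho)$ is \emph{far} if $\Pr(|x-y|\le d)\to0$, that is, if $\Pr(\ip xy\ge t)\to0$.

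\emph{Step 2: nearly opposite noises give far pairs.} In this step $T$ and $\rho$ are fixed, and $o(1)$ denotes a term tending to zero in probability. Put
\[
\kappa=\Phi'(u_0)\in\left[\frac1{r+\tau},\frac1r\right],\qquad G_s=\sqrt{2/n}\int_0^se^{\kappa^2s'}dB_{s'}.
\]
Given $Z_0$, the vector $G_s$ is an isotropic Gaussian with mean square norm at most $e^{2\kappa^2s}/\kappa^2$. So $|G_s|\le e^{\kappa^2s}/\kappa+o(1)$. By \eqref{eq:drift} and \eqref{eq:slow}, $|\nabla U(Z_s)|\le\kappa+o(1)$. Both errors tend to zero in $L^2$, uniformly for $s\le T$. It\^o's formula, whose martingale term here has variance $O(1/n)$, gives
\[
\ip{Z_T-Z_0}{G_T}=\int_0^T\big(2e^{\kappa^2s}-\ip{\nabla U(Z_s)}{G_s}\big)ds+o(1)\ge\frac{e^{\kappa^2T}-1}{\kappa^2}-o(1).
\]
Thus $V=\kappa e^{-\kappa^2T}G_T$ satisfies $|V|\le1+o(1)$ and $\ip{Z_T-Z_0}V\ge(1-e^{-\kappa^2T})/\kappa-o(1)$. The same holds for $Z'_T$ and the vector $V'$ built from $B'$. Moreover, $|V+V'|\le\sqrt{2+2\rho}+o(1)$. With probability $1-o(1)$, both $Z_0$ and $Z'_T$ are within $\tau$ of the unit sphere, so $|Z'_T-Z_0|\le4$. The identity
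\[
\ip{Z_T-Z'_T}V=\ip{Z_T-Z_0}V+\ip{Z'_T-Z_0}{V'}-\ip{Z'_T-Z_0}{V+V'}
\]
now shows that $|Z_T-Z'_T|\ge2/\kappa-\eta-o(1)$ for all large $T$ and all $\rho$ near $-1$.

With probability $1-o(1)$ we have $1/\kappa=r+u_0$. By \eqref{eq:slow}, rounding moves each point by at most $u_0+\eta+o(1)$. Therefore $|x-y|\ge2r-3\eta-o(1)=d+\eta-o(1)$, and these pairs $(T,\rho)$ are far.

\emph{Step 3: continuation.} Given $Z_0$, the point $Z_T$ is a function of $B$. Formula \eqref{eq:mehler} also holds for the Wiener chaos expansion of such functions. By \eqref{eq:mom}, Lemma~\ref{lem:cont} applies in the variable $\rho$, and so $(T,0)$ is far for all large $T$.

At $\rho=0$, the right side of \eqref{eq:mom} equals $\|P_Tm_k\|_2^2$. By the spectral theorem, this is $\int_0^\infty e^{-2T\zeta}d\nu(\zeta)$ for a positive measure $\nu$ of mass at most $1$. Lemma~\ref{lem:cont} therefore applies in the variable $T$, on the right half-plane. Hence $(T,0)$ is far for every $T>0$.

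When $\rho=0$, however, $x$ and $y$ are independent and identically distributed given $Z_0$. Thus $\E[|x-y|^2\mid Z_0]\le2\E[|x-Z_0|^2\mid Z_0]$. Also $|x-Z_0|\le u_0+\eta+2|Z_T-Z_0|$. Using $|x-y|\le2$ on the event $u_0>\tau$, we get
\[
\E|x-y|^2\le2\big(\tau+\eta+2\sqrt{2T}+2T/r\big)^2+o(1).
\]
Since $\tau+\eta<d/\sqrt2$, the limit of the right side is below $d^2$ for small $T$. Then $(T,0)$ is not far, a contradiction.
\end{IEEEproof}

\section{Bounds on the Chromatic Number}\label{sec:colour}

\subsection{Colourings versus codes}
Our bounds on measure also constrain colourings that are not measurable.

\begin{proposition}\label{prop:transfer}
For $n\ge5$ and $-1<t<1$, we have $\chi(\Q^n)\ge1/M(n,t)$.
\end{proposition}
\begin{IEEEproof}
Let $k=\chi(\Q^n)$. The abelian group $\Q^n$ acts by translation on the compact space of its proper $k$-colourings, so there is an invariant probability measure. Choose a colour that appears at the origin with probability at least $1/k$. Let $F$ be the indicator of this event, and let $U_v$ be the translation operators on $L^2$. Then $\ip{U_vF}F=0$ for every rational unit vector $v$.

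Let $\Gamma$ be the Borel set of characters of $\Q^n$ of the form $v\mapsto e^{2\pi i\ip\xi v}$ with $\xi\in\R^n$. Let $G$ be the spectral projection of $F$ onto $\Gamma$. Put $N_j=1!\,2!\cdots j!$. Any character $\psi$ agrees on $N_j^{-1}\Z^n$ with $e^{2\pi i\ip{\xi_j}v}$ for a unique $\xi_j\in[-N_j/2,N_j/2)^n$. If $\psi\notin\Gamma$, then $|\xi_j|\to\infty$, because a finite limit point of the $\xi_j$ would represent $\psi$ on all of $\Q^n$.

Average $\psi$ over $N_j^{-1}\Z^n\cap[0,1/\ell)^n$, and let first $j\to\infty$ and then $\ell\to\infty$. Summing geometric series shows that the limit is $0$ for $\psi\notin\Gamma$. It is $1$ for $\psi\in\Gamma$. So $G$ is an $L^2$ limit of averages of translates of $F$, which gives $0\le G\le1$ and $\E G\ge1/k$.

Next, $\int\psi\,d\sigma_{N_j}\to0$ for $\psi\notin\Gamma$. Indeed, if its modulus exceeds $\eta$ for a large $j$, then Theorem~\ref{thm:lattice}(ii) places $\xi_j$ within $L$ of $(N_j/q)\Z^n\subseteq N_{j-1}\Z^n$. This forces $|\xi_{j-1}|\le L$, which happens only finitely often. By the spectral theorem and dominated convergence,
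\[
0=\int\ip{U_vF}F\,d\sigma_{N_j}(v)=\int\ip{U_vG}G\,d\sigma_{N_j}(v)+o(1).
\]
Since $G$ has spectrum in $\Gamma$, the family $U_vG$ extends to an $L^2$-continuous stationary field $(G_v)_{v\in\R^n}$ with values in $[0,1]$. Take a jointly measurable version. The function $\E[G_vG_0]$ is continuous and nonnegative. Its integral over the unit sphere is zero by Theorem~\ref{thm:lattice}(i), so it vanishes on that sphere.

Finally, let $A=\{x\in S^{n-1}:G_{x/d}>0\}$. Points with $\ip xy=t$ satisfy $|x/d-y/d|=1$. Hence $\E\,h_A(t)=0$, while $\E\,\sigma(A)\ge1/k$. Some realization of $A$ is an $(n,t)$-code of measure at least $1/k$.
\end{IEEEproof}

\subsection{The asymptotic number of colours}
We combine this proposition with a Euclidean version of Proposition~\ref{prop:GV}.

\begin{theorem}\label{thm:chi}
We have $(1+\sqrt2-o(1))^n\le\chi(\Q^n)\le\chi(\R^n)\le(3\sqrt3/2+o(1))^n$.
\end{theorem}
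\begin{IEEEproof}
The lower bound follows from Proposition~\ref{prop:transfer} and Theorem~\ref{thm:small} on letting $t\to1$.

For the upper bound, put $\eta=1/n$ and $D=\{sw:w\in S^{n-1},\ 0\le s\le1+2\eta+|w_1|\}$. The coordinate $w_1$ of a uniform unit vector has density at most $n(1-w_1^2)^{(n-3)/2}$. Also $\max_{0\le s\le1}(1+s)\sqrt{1-s^2}=3\sqrt3/4$. Therefore
\[
\operatorname{vol}D=\omega_n\E(1+2\eta+|w_1|)^n\le\omega_n(3\sqrt3/4+o(1))^n.
\]
Take a Poisson process of intensity $1/\operatorname{vol}D$ on $\R^n/10\Z^n$, and lift it to a periodic set of centres. To each centre $c$ assign the cell
\[
K_c=\Big\{y:\ |y-c|<\tfrac12,\ \ \Big\langle y-c,\frac{c'-c}{|c'-c|}\Big\rangle<\frac{|c'-c|-1}2\text{ for all centres }c'\ne c\Big\}.
\]
Distances within a cell are below $1$, and distances between cells exceed $1$. So the union $K$ of the cells can serve as a colour class.

The ball of radius $\eta$ about $x$ lies in $K_c$ if $|x-c|<1/2-\eta$ and there is no other centre in the copy of $D$ centred at $c$ with axis $x-c$. That copy embeds in the torus, and the cells are disjoint. By the Mecke formula for the Poisson process, the ball lies in $K$ with probability at least
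\[
p=\frac{\omega_n(1/2-\eta)^n}{e\operatorname{vol}D}\ge(3\sqrt3/2+o(1))^{-n}.
\]
The torus is covered by $e^{O(n\log n)}$ balls of radius $\eta$. By the union bound, $O(n\log n)/p$ independent copies of $K$ cover $\R^n$ with positive probability.
\end{IEEEproof}

\section{Numerical Results}
Table~\ref{tab:num} compares our results with those quoted in the Introduction. Each entry bounds the base $c$ of a quantity growing as $(c+o(1))^n$. The colouring in Theorem~\ref{thm:chi} is measurable, so the last two rows share the same new bounds.

\begin{table}[h]
\centering
\caption{Bounds on the exponential base}\label{tab:num}
\begin{tabular}{|l|c|c|}
\hline
Quantity & Earlier range & This paper\\
\hline
$1/M(n,0)$ & $[1.154,\ \sqrt2\,]$ & $\sqrt2$\\
$\chi(\R^n)$ & $[1.239,\ 3]$ & $[2.414,\ 2.599]$\\
Measurable chromatic number of $\R^n$ & $[1.268,\ 3]$ & $[2.414,\ 2.599]$\\
\hline
\end{tabular}
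\end{table}

\section{Concluding Remarks}
Prescribing the energy in three subblocks turned one forbidden inner product into an almost forbidden interval. Analytic continuation then gave the exact rate for $t\le1/3$, which settles the double cap conjecture on the exponential scale. It also gave the lower bound $(1+\sqrt2-o(1))^n$ on the chromatic number of space.

We have not proved the double cap conjecture in its exact form for any fixed dimension, and our compactness argument gives no estimate for the $o(n)$ term. The rate for $t>1/3$ and the exact growth of $\chi(\R^n)$ also remain undetermined.

\end{document}
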